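\documentclass[10pt, a4paper, reqno]{amsart}

\usepackage{amsthm, amsmath, amssymb}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{condition}{Condition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\km}{\mathfrak{m}}
\newcommand{\kn}{\mathfrak{n}}
\newcommand{\ks}{\mathfrak{s}}
\newcommand{\kL}{\mathfrak{L}}
\newcommand{\kD}{\mathfrak{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Polynomials generating Galois extensions of local fields]{The least ramification and the
proportion of Eisenstein polynomials generating Galois extensions of degree $p^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p\geq7$ be a prime and $K$ a local field whose residue field has $q=p^f$ elements. Assume that
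$f\geq2$ and that $K$ is not the unramified quadratic extension of $\Q_p$. We determine exactly how
little an infinite totally ramified Galois $p$-extension of $K$ can ramify: the supremum of its upper
breaks is at least an explicit rational number $\sigma_q$, and this value is attained. For even $f$
we have $\sigma_q=(\sqrt q+1)/(\sqrt q-1)$. For odd $f$ the value is governed by the twisted affine
Lie algebra $A_2^{(2)}$.

We deduce that the proportion of Eisenstein polynomials of degree $p^n$ which generate a Galois
extension is $q^{-(\sigma_q+o(1))p^n}$. For almost all of these the Galois group has abelianization
$(\Z/p\Z)^f$, and its derived length tends to infinity with $n$.

The last section studies the Serre relations of types $A_1^{(1)}$ and $A_2^{(2)}$ in characteristic
$p$, on which the lower bound rests.
\end{abstract}

\maketitle

\section{Introduction}

This paper asks how many Eisenstein polynomials of degree $p^n$ over a local field $K$ generate a
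Galois extension, and what the typical such extension looks like, when no assumption is made on the
Galois group.

Lbekkouri \cite{Lb} characterized these polynomials in degree $p^2$ over $\Q_p$, for odd $p$. There a
totally ramified Galois $p$-extension has to be cyclic. Monge \cite{Mo} treated degrees $p^2$ and
$p^3$ over unramified fields, imposing cyclicity, and classified the polynomials of degree $p^2$
whose Galois group is a $p$-group. His criteria for cyclicity start from the ramification breaks,
which are understood for cyclic extensions through the work of Maus and Miki \cite{Ma,Mi}. Much less
is known about the breaks of non-abelian extensions. They need not be integers (see \cite{EK}), and
Abrashkin's description of the ramification filtration \cite{Ab1} is confined to nilpotency class less
than $p$. The contribution of the Galois extensions to Serre's mass formula \cite{Se2} is known in
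degree $p$, see \cite{Da}.

By the mass formula, the extensions generated most often are those with the smallest different. So in
large degree the question is a local analogue of the problem of the smallest root discriminant of an
infinite tower. We solve it exactly. Let $q=p^f$ be the cardinality of the residue field, with
$f\geq2$, and put $m=\lfloor f/2\rfloor$ and
\begin{equation}\label{sigma}
\sigma_q=1+\delta,\qquad
\delta=\begin{cases}
\dfrac{2}{p^m-1} & \text{if }f=2m,\\[3mm]
\dfrac{q+1}{p^m(q-1)}+\dfrac{3q+1}{q(q-1)} & \text{if }f=2m+1.
\end{cases}
\end{equation}
Let $p\geq7$, and let $K$ have either characteristic, excluding only the unramified quadratic
extension $\Q_{p^2}$ of $\Q_p$. We show that for $v<\sigma_q$ there are only finitely many totally
ramified Galois $p$-extensions of $K$ with all upper breaks at most $v$, whereas for $v=\sigma_q$
there is an infinite one (Theorem \ref{theo2}). It follows that the smallest exponent of the different
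in degree $p^n$ is $(1+\sigma_q+o(1))p^n$, and that an Eisenstein polynomial of this degree generates
a Galois extension with probability $q^{-(\sigma_q+o(1))p^n}$ (Theorem \ref{theo3}). The cyclic
extensions, and even those of any bounded derived length, account for a vanishing part of this
probability.

The extremal extension is given by an explicit equation in $2\times2$ or $3\times3$ matrices. For the
lower bound we show that, when the last break is less than $2$, its digits in base $p$ impose
relations on the graded Lie algebra of the Galois group, in every nilpotency class. If the breaks are
at most $\sigma_q$, these include the Serre relations of an affine Kac--Moody algebra. If they stay
away from $\sigma_q$, there is one more relation, and it forces the group to be finite.

For even $f$ the constant is the one suggested by the Drinfeld--Vl\u adu\c t bound \cite{DV} on points
of curves. That bound applies to covers with a completely split rational point, and we make no such
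assumption. For odd $f$ our constant is strictly larger than $(\sqrt q+1)/(\sqrt q-1)$. As a by-product
of the construction we obtain curves with many points, which we compare with those of \cite{Zi,BBGS}.

We do not determine the constant for $f=1$, for $K=\Q_{p^2}$, or for $p\leq5$.

\subsection{Acknowledgements}
Several ideas come from earlier work. The relations of Proposition \ref{digits} are modelled on the
leading terms of Abrashkin's generators of the ramification ideals \cite{Ab1}, whose link with
connections is explained in \cite{Ab2}. Our proof is independent of his and has no restriction on the
class. Reading the last break as a radius goes back to Deligne \cite{De} and Abbes--Saito \cite{AS},
and matrix equations for $p$-extensions go back to Inaba \cite{In}. Our equation resembles those for
torsion points of Drinfeld modules, which underlie the towers of \cite{BBGS}. The reflection argument
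of the last section is the usual one for Kac--Moody algebras \cite{Ka}. Presentations of modular loop
algebras up to a central extension appear in \cite{Ca}.

\section{Preliminaries}

We assume $p\geq7$ and $f\geq2$ unless stated otherwise, and we number ramification groups as in
\cite{Se1}. We call an extension $L/K$ \emph{admissible} if it is Galois and totally ramified and its
group $G$ is a finite or infinite pro-$p$ group. Its \emph{last break} is
$u(L/K)=\sup\{v:G^v\neq1\}$. If $L/K$ has finite degree $N$ and different $\kD$, we put
\begin{equation}\label{mean}
s(L/K)=\frac{v_L(\kD)-N+1}{N}=\int_0^\infty\Bigl(1-\frac1{|G^v|}\Bigr)dv .
\end{equation}
The second equality is Hilbert's formula for the different, written in the upper numbering. It shows
that $s(L/K)\leq u(L/K)\leq 2s(L/K)$.

We will compare numbers with $\delta$ by means of its expansion in base $p$, which is
\begin{equation}\label{expansion}
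\delta=\begin{cases}
2p^{-m}+2p^{-2m}+2p^{-3m}+\cdots & (f\text{ even}),\\
p^{-m}+3p^{-f}+\sum_{l\geq1}\bigl(2p^{-lf-m}+4p^{-(l+1)f}\bigr) & (f\text{ odd}).
\end{cases}
\end{equation}

\begin{prop}\label{compact}
There are at most $p^{n^3+n(fv+1)}$ admissible extensions of degree $p^n$ with last break at most
$v$. If $L_i/K$ are admissible, $[L_i:K]\to\infty$ and $\limsup u(L_i/K)\leq v$, then there is an
infinite admissible $L/K$ with $u(L/K)\leq v$, each of whose finite subextensions lies in infinitely
many $L_i$.
\end{prop}

\begin{proof}
By local class field theory, the group of the maximal $p$-extension with breaks at most $v$ has at
most $fv+1$ generators. There are at most $p^{n^3}$ groups of order $p^n$, as one sees by counting
power-commutator presentations. This gives the first claim. For the second, choose in each $L_i$ a
chain of Galois subextensions of degrees $p,p^2,\dots$. By the first claim there are finitely many
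possibilities in each degree for large $i$, and a diagonal argument produces an infinite chain.
\end{proof}

\subsection{Reduction to characteristic $p$}
Write $\Gamma_K$ for the absolute Galois group of $K$.

\begin{prop}\label{transfer}
Let $K\neq\Q_{p^2}$ have characteristic $0$, and let $E$ be the local field of characteristic $p$ with
the same residue field. For some $v>\sigma_q$ there is an isomorphism
$\Gamma_E/\Gamma_E^v\cong\Gamma_K/\Gamma_K^v$ preserving the inertia group and the upper filtration.
\end{prop}

\begin{proof}
Let $e=v_K(p)$, and let $K_\infty$ be obtained by adjoining a compatible system of $p$-power roots of
a uniformizer. The $i$-th step of this tower has its only break at $p^ie/(p-1)$. So $K_\infty/K$ is
totally ramified and arithmetically profinite, and for $v<pe/(p-1)$ we have $\psi_{K_\infty/K}(v)=v$
and $\Gamma_{K_\infty}\Gamma_K^v=\Gamma_K$. The theory of the field of norms \cite[\S3]{Wi} identifies
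$\Gamma_E$ with $\Gamma_{K_\infty}$ in such a way that
$\Gamma_E^{\psi_{K_\infty/K}(v)}=\Gamma_{K_\infty}\cap\Gamma_K^v$. This gives the isomorphism for all
$v<pe/(p-1)$. Finally, \eqref{expansion} shows that $\sigma_q<2$, and that $\delta<1/(p-1)$ when
$f\geq3$. Hence $\sigma_q<pe/(p-1)$ unless $e=1$ and $f=2$.
\end{proof}

\subsection{Taylor series and the last break}
In this subsection $K=k((1/t))$, with $k$ any perfect field of characteristic $p$. We extend
$\deg=-v_K$, and a corresponding absolute value, to a complete algebraically closed overfield.

Let $L=k((\pi))$ be a finite non-trivial admissible extension with group $G$, and write $1/t=h(\pi)$.
For each Laurent series $y(\pi)\in L$, the Taylor expansion $y(\pi+w)\in L[[w]]$ converges for
$|w|<|\pi|$. The series
\[
E(w)=\frac1{h(\pi+w)}-\frac1{h(\pi)}=\sum_{i\geq1}a_iw^i
\]
has $a_1=-t^2h'(\pi)\neq0$, so it has a compositional inverse $W(\eps)$. We define
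\[
\tau:L\longrightarrow L[[\eps]],\qquad \tau\bigl(y(\pi)\bigr)=y\bigl(\pi+W(\eps)\bigr).
\]
This is a homomorphism of $k$-algebras, it is the identity modulo $\eps$, and on $K$ it is the
substitution $t\mapsto t+\eps$.

\begin{prop}\label{radius}
Let $u=u(L/K)$.
\begin{enumerate}
\item For every $y\in L$ the series $\tau(y)$ converges on the disc $\deg\eps<1-u$.
\item If $\gamma>0$ and $L$ is generated over $K$ by elements $y$ for which $\tau(y)$ converges on the
disc $\deg\eps<-\gamma$, then $u\leq1+\gamma$.
\end{enumerate}
\end{prop}

\begin{proof}
By Weierstrass preparation, the zeros of $E$ in $|w|<|\pi|$ are the $g\pi-\pi$ for $g\in G$. Let $w_0$
be a non-zero one of least absolute value $\rho$. The Newton polygon gives $|a_i|\rho^i\leq|a_1|\rho$
for all $i$. Now $h'(\pi)$ generates $\kD$, and $v_K(\kD)+v_K(w_0)=1+u$ by
\cite[Chap.~IV, \S3, Lemma 3]{Se1}. Therefore $\deg(a_1w_0)=1-u$.

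The bounds on the $a_i$ imply that the coefficients of $W=\sum b_j\eps^j$ satisfy
$|b_j|(|a_1|\rho)^j\leq\rho$. So $W$ converges for $\deg\eps<1-u$, with values in $|w|\leq\rho<|\pi|$.
This proves (1).

In (2), the elements whose series converge on the given disc form a ring containing $K$ and the
generators. This ring is $L$, so $W=\tau(\pi)-\pi$ converges there. If $u>1+\gamma$, then $W$ converges
on the closed disc $\deg\eps\leq1-u$, into which $E$ maps the closed disc $|w|\leq\rho$. The formal
identity $W(E(w))=w$ then holds on the latter disc. At $w=w_0$ it gives $0=w_0$, a contradiction.
\end{proof}

\subsection{Two Lie algebras}
Put $(r,a,b)=(2,2,2)$ if $f$ is even, and $(r,a,b)=(3,4,1)$ if $f$ is odd. In the ring of $r\times r$
matrices over $\F_p[z]$, with matrix units $E_{ij}$, let
\[
\xi=E_{12}+\dots+E_{r-1,r},\qquad \eta=zE_{r1}.
\]
Let $\kn$ be the Lie algebra they generate over $\overline\F_p$. It is the positive part of the loop
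algebra of type $A_1^{(1)}$ or $A_2^{(2)}$ respectively. Direct computation gives
$(\ad\xi)^{a+1}\eta=(\ad\eta)^{b+1}\xi=0$ and
\begin{equation}\label{strings}
(\ad\eta)^2E_{1r}=-2z^2E_{r1},\qquad
(\ad\xi)^aE_{r1}=\begin{cases}-2E_{12}&(r=2),\\ 6E_{13}&(r=3).\end{cases}
\end{equation}
In particular $\kn$ contains $z^jE_{1r}$ and $z^jE_{r1}$ for all odd $j\geq1$, so it is not solvable.

\begin{prop}\label{serre}
Let $M$ be a graded Lie algebra over $\overline\F_p$, generated by elements $x,y$ of degree $1$ such
that $(\ad x)^{a+1}y=(\ad y)^{b+1}x=0$. Then either $M$ has finite dimension, or $x\mapsto\xi$,
$y\mapsto\eta$ defines a surjection $M\to\kn$ with central kernel.
\end{prop}

The proof is postponed to the last section.

\section{An infinite extension with small ramification}

In this section $p\geq5$ is enough. Let $K=\F_q((1/t))$. Since $\xi^3=\eta^2=0$, the exponentials
$\exp(s\xi)$ and $\exp(s\eta)$ are polynomials in $s$ and define one-parameter groups. We consider the
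equation
\begin{equation}\label{lang}
X^{(q)}=A(t)X,\qquad A(t)=\exp\bigl(t^{p^{f-m}}\eta\bigr)\exp(t\xi),
\end{equation}
where $X\mapsto X^{(q)}$ fixes $z$ and raises the coefficients to the $q$-th power.

Modulo $z^N$, the non-empty products of $\xi$ and $\eta$ span a nilpotent $\F_p$-algebra $\km$, because
both matrices are strictly upper triangular modulo $z$. By Lang's theorem, the solutions of
\eqref{lang} in the unipotent algebraic group $1+\km$ form an \'etale torsor over the affine line, under
the $p$-group $1+\km\otimes\F_q$. The coefficients of one solution therefore generate a Galois
$p$-extension $F_N$ of $\F_q(t)$, which is unramified outside $\infty$ and does not depend on the
solution. These fields form a tower.

We have $A(0)=1$, so the place $t=0$ splits completely and $F_N$ has constant field $\F_q$. The place
$\infty$ is totally ramified. Otherwise its inertia groups would lie in a normal subgroup of index $p$,
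and the projective line would have a non-trivial geometrically connected unramified cover. The residue
degree at $t=1$ is the order of $A(1)$ modulo $z^N$. The trace of $A(1)$ is $r+z/(r-1)!$, which is
transcendental over $\F_p$, so $A(1)$ has infinite order and $[F_N:\F_q(t)]\to\infty$. Hence
$L=\bigcup_NKF_N$ is an infinite admissible extension of $K$.

To bound its breaks, work in $KF_N$ and write $\tau(X)=RX$, with $R\equiv1$ modulo $\eps$. Applying
$\tau$ to \eqref{lang} gives
\[
R=A(t+\eps)^{-1}R^{(q)}A(t).
\]
Put $(\nu_{2l},\zeta_{2l})=(q^l,\xi)$ and $(\nu_{2l+1},\zeta_{2l+1})=(q^lp^{f-m},\eta)$, and let
\[
P_i(t)=\exp(t^{\nu_{i-1}}\zeta_{i-1})\cdots\exp(t^{\nu_0}\zeta_0),\qquad
Y_i=P_i(t)^{-1}\zeta_iP_i(t).
\]
By iteration, $R$ is the $\eps$-adic limit of $P_i(t+\eps)^{-1}P_i(t)$. As
$(t+\eps)^{\nu_i}=t^{\nu_i}+\eps^{\nu_i}$, we obtain
\begin{equation}\label{product}
R=\exp(-\eps^{\nu_0}Y_0)\exp(-\eps^{\nu_1}Y_1)\exp(-\eps^{\nu_2}Y_2)\cdots .
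\end{equation}

We claim that $\deg_tY_i\leq\delta\nu_i$. Conjugation by $\exp(s\xi)$ has degree at most $a=2(r-1)$ in
$s$, and conjugation by $\exp(s\eta)$ has degree at most $2$. There are three cases.
\begin{itemize}
\item If $f$ is even, then $\deg_tY_i\leq2(\nu_{i-1}+\nu_{i-2}+\cdots)\leq\delta\nu_i$.
\item If $f$ is odd and $\zeta_i=\eta$, then
\[
\deg_tY_i\leq4\nu_{i-1}+2\nu_{i-2}+4\nu_{i-3}+\dots\leq\frac{4p^m+2}{q-1}\,\nu_i\leq p^{-m}\nu_i,
\]
where the last step uses $p\geq5$.
\item If $f$ is odd and $\zeta_i=\xi$, the first two conjugations have smaller degree. We have
$\eta\xi\eta=0$, so the first one gives $\xi+s[\xi,\eta]$. Now $\xi$ commutes with $\exp(s\xi)$, while
$[\xi,\eta]$ lies on the first subdiagonal, so the second one has degree at most $3$. By
\eqref{expansion},
\[
\deg_tY_i\leq\nu_{i-1}+3\nu_{i-2}+2\nu_{i-3}+4\nu_{i-4}+2\nu_{i-5}+\dots\leq\delta\nu_i.
\]
\end{itemize}
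By \eqref{product}, the coefficient of $\eps^j$ in $R$ has degree at most $\delta j$. So $\tau(X)$
converges for $\deg\eps<-\delta$, and Prop.~\ref{radius}(2) yields the following.

\begin{theo}\label{theo1}
For $p\geq5$ and $f\geq2$, equation \eqref{lang} defines an infinite totally ramified Galois
$p$-extension of $\F_q((1/t))$ whose upper breaks are all at most $\sigma_q$.
\end{theo}

We note a global by-product. If $D=[F_N:\F_q(t)]$, then $F_N$ has at least $D$ rational places, and by
\eqref{mean} and the Hurwitz formula its genus $g$ satisfies $2g\leq\delta D+1$. So Ihara's constant,
the upper limit of the number of rational points divided by the genus, is at least $2/\delta$. For even
$f$ this is the known optimal value $\sqrt q-1$. For odd $f$ we have $\delta<p^{-m}+4/q$, so
$2/\delta$ exceeds the bound
\[
2\Bigl(\frac1{p^m-1}+\frac1{p^{m+1}-1}\Bigr)^{-1}
\]
of \cite{BBGS}, which is due to Zink \cite{Zi} when $m=1$. For $q=125$ the two values are
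$8.79\ldots$ and $6.85\ldots$.

\section{Extensions whose last break is less than $2$}

Let $K=\F_q((1/t))$ and $k=\overline\F_p$. Let $L/K$ be a non-trivial admissible extension with group
$G$ and last break $u<2$. The group $G$ is finitely generated, by class field theory. Let $\km$ now be
the augmentation ideal of $\F_p[[G]]$, and let $\kL$ be the Lie subalgebra of
$\bigoplus_c(\km^c/\km^{c+1})\otimes k$ generated by the elements of degree $1$. On a tensor product
over $\F_p$ we write $\phi$ for the $p$-th power map of the second factor. Thus $\phi$ is a semilinear
automorphism of $\kL$.

\begin{prop}\label{digits}
The degree $1$ part of $\kL$ is spanned by elements $x_j=\phi^{-j}(x_0)$, $j\in\Z$, with
$x_{j+f}=x_j$ and the following property. Whenever $0\leq d_1,\dots,d_l<p$ and
$\sum_{n=1}^l d_np^{-n}>u-1$, we have for every $j$
\begin{equation}\label{word}
(\ad x_{j+l})^{d_l}\cdots(\ad x_{j+2})^{d_2}(\ad x_{j+1})^{d_1}x_j=0 .
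\end{equation}
\end{prop}

\begin{proof}
The element $x_0$ constructed below depends only on the maximal elementary abelian subextension, and
each relation can be checked in a finite quotient. So we may assume that $G$ is finite.

\emph{A normal form.} Take $\theta\in L$ of trace $1$ and put
$X=\sum_gg^{-1}\otimes g(\theta)\in1+\km\otimes L$. An element $g$, acting on the coefficients, sends $X$
to $Xg$. Hence $A=\phi(X)X^{-1}$ has coefficients in $K$. We now extend the residue field to $k$, which
does not change the ramification. Replacing $X$ by $BX$ replaces $A$ by $\phi(B)AB^{-1}$, and
\[
k((1/t))=(\phi-1)k((1/t))\oplus\bigoplus_{c\geq1,\ p\nmid c}kt^c.
\]
Working modulo successive powers of $\km$, we can therefore arrange that
\[
\phi(X)=AX,\qquad A=1+\sum_{c\geq1,\ p\nmid c}N_ct^c,\qquad N_c\in\km\otimes k,
\]
the sum being finite. From now on we write $\km$ also for $\km\otimes k$. Let $x_0$ be the class of $N_1$
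modulo $\km^2$. It is the coefficient of $t$ in the reduced form of an Artin--Schreier class defined
over $K$, so $\phi^f(x_0)=x_0$.

\emph{Vanishing coefficients.} Write $\tau(X)=RX$. Then $R=A(t+\eps)^{-1}\phi(R)A(t)$, so
\begin{equation}\label{iterate}
R\equiv\Pi_i(t+\eps)^{-1}\Pi_i(t)\pmod{\eps^{p^{i+1}}},\qquad
\Pi_i=\phi^i(A)\cdots\phi(A)A .
\end{equation}
Let $C_i(\gamma)$ be the coefficient of $\eps^{p^i}t^{\gamma p^i}$ in \eqref{iterate}. By
Prop.~\ref{radius}(1), for each $\gamma>u-1$ we have $C_i(\gamma)=0$ for all large $i$.

Expand the inverses in \eqref{iterate} as geometric series. Then $C_i(\gamma)$ is a linear combination
of products $\phi^{i-n_1}(N_{c_1})\cdots\phi^{i-n_s}(N_{c_s})$ with all $n_\lambda\geq0$. Comparing total
degrees in $t$ and $\eps$ gives
\begin{equation}\label{weight}
c_1p^{-n_1}+\dots+c_sp^{-n_s}=1+\gamma .
\end{equation}

\emph{Integer values of $\gamma$.} Let $\gamma=c-1$, with $c\geq2$ prime to $p$. The only term with
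$s=1$ is $-c\,\phi^i(N_c)$. All the others have $s\geq2$ and $\sum c_\lambda\geq c$. Suppose that
$N_c\in\km^{\min(c,h)}$ for all $c$, as is the case for $h=1$. Then these other terms lie in
$\km^{\min(c,h+1)}$, and so does $N_c$. By induction on $h$ we get $N_c\in\km^c$ for all $c$.

Let $\bar N_c$ be the class of $N_c$ in $\km^c/\km^{c+1}$, and put $\bar A=1+\sum\bar N_ct^c$. Modulo
$\km^{c+1}$, only terms with all $n_\lambda=0$ contribute to $C_i(c-1)$. So the coefficient of $t^{c-1}$
in $\bar A^{-1}\,d\bar A/dt$ vanishes for $2\leq c<p$, which means that
\begin{equation}\label{exp}
\bar N_c=x_0^c/c!\qquad(1\leq c<p).
\end{equation}

We can now see that the $x_j$ span $\km/\km^2$. Their span is stable under $\phi$, hence defined over
$\F_p$. If it were proper, it would be killed by a non-trivial character $\chi:G\to\F_p$, viewed as a
linear form on $\km/\km^2$. Then $y=\chi(X-1)$ would satisfy $y^p-y=\chi(A-1)=0$, although
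$g(y)=y+\chi(g)$ for all $g$. This is absurd.

\emph{Fractional values of $\gamma$.} Let $\gamma=\sum d_np^{-n}$ be as in the statement, and put
$d=1+\sum d_n$. For a term of $C_i(\gamma)$, let $e_n$ be the sum of the $c_\lambda$ with
$n_\lambda=n$. The term lies in $\km^{\sum e_n}$, and $\sum_{n\geq0}e_np^{-n}=1+\gamma$ by
\eqref{weight}. Carrying in base $p$ lowers the sum of the digits. Hence $\sum e_n\geq d$, with equality
only if $e_0=1$ and $e_n=d_n$ for all $n\geq1$, where $d_n=0$ for $n>l$.

In the case of equality, the factors with $n_\lambda\geq1$ have total degree $\gamma p^i<p^i$ in $t$
and $\eps$. So the single factor with $n_\lambda=0$ has to supply $\eps^{p^i}$, and the others supply
only powers of $t$. It follows that, modulo $\km^{d+1}$, we obtain $C_i(\gamma)$ as follows. We start
from $-\phi^i(x_0)$, conjugate by $\phi^{i-n}(\bar A)$ for $n=1,2,\dots$ in turn, and each time keep the
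coefficient of $t^{d_np^{i-n}}$. By \eqref{exp}, the $n$-th operation is
$(-\ad\phi^{i-n}(x_0))^{d_n}/d_n!$. Thus $C_i(\gamma)=0$ gives \eqref{word} for $j=-i$, and applying
powers of $\phi$ gives it for all $j$.
\end{proof}

\begin{prop}\label{finite}
If $\kL$ has finite dimension, then $G$ is finite.
\end{prop}

\begin{proof}
Let $D_c=G\cap(1+\km^c)$. The restricted Lie algebra $\bigoplus D_c/D_{c+1}$ is generated in degree $1$
\cite[Chap.~12]{DDMS}, so over $k$ it is spanned by iterated $p$-th powers of homogeneous elements of
$\kL$. Hence $D_c=D_{c+1}$ for all large $c$ prime to $p$. By a theorem of Lazard, a finitely generated
pro-$p$ group with $D_c=D_{c+1}$ for some $c$ has finite rank \cite[Theorem 11.4]{DDMS}. So $G$ has an
open normal uniform subgroup $H$, of dimension $d$ say.

Suppose that $d\geq1$. It is known that the breaks are then unbounded (see \cite[\S1.2]{Wi}), and we
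include the short argument. Let $K_i$ be the fixed field of $H^{p^i}$, and put $b_i=u(K_{i+1}/K_i)$. For
$i\geq1$ we have $\Gal(K_{i+2}/K_i)\cong(\Z/p^2\Z)^d$. In characteristic $p$, the $p$-th power of a unit
of level $b_i$ has level $pb_i$, so class field theory gives $u(K_{i+2}/K_i)\geq pb_i$. The function
$\psi_{K_{i+1}/K_i}$ has slope $p^d$ beyond $b_i$, whence $b_{i+1}\geq p^d(p-1)b_i$. Therefore
$u\geq b_i/[K_i:K]\to\infty$, a contradiction.
\end{proof}

Assume from now on that $G$ is infinite and that $u\leq\sigma_q$. Then \eqref{word} holds for every
sequence of digits which is lexicographically greater than \eqref{expansion}. A single digit $1$ in a
position $n<m$ gives $[x_j,x_{j+n}]=0$. Using the periodicity we obtain the first condition.

\begin{condition}\label{c1}
We have $[x_j,x_l]=0$ unless $l\equiv j\pm m\pmod f$.
\end{condition}

For even $f$ we next use $3p^{-m}>\delta$. For odd $f$ we use $2p^{-m}>\delta$ and
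$p^{-m}+4p^{-f}>\delta$. In both cases we get the Serre relations.

\begin{condition}\label{c2}
We have $(\ad x_j)^{a+1}x_{j+m}=(\ad x_{j+m})^{b+1}x_j=0$.
\end{condition}

Let $M_j$ be the subalgebra generated by $x_j$ and $x_{j+m}$, and let $M_j'$ be its derived algebra. We
want to show that the other generators centralize $M'_j$. For even $f$ this is immediate from Condition
\ref{c1}.

Let $f$ be odd, and put $w_j=[x_j,x_{j+m}]$. Then $w_j$ commutes with $x_{j+n}$ for all $0<n<f$. For
$n<m$ this follows from Condition \ref{c1}, for $n=m$ from Condition \ref{c2}, and for $n>m$ from
\eqref{word}, since $p^{-m}+p^{-n}>\delta$. In particular $w_{j-m}$ centralizes $M_j$, and likewise
$[w_j,w_{j+m}]=0$. The subalgebra generated by $x_j$ and $w_j$ is stable under $\ad x_{j+m}$, so it
contains $M_j'$. As $w_{j+m}$ commutes with both its generators, $w_{j+m}$ centralizes $M'_j$.

Now let $l\not\equiv j,j+m$. The derivation $\ad x_l$ kills $w_j$. By Condition \ref{c1} it sends $x_j$
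and $x_{j+m}$ to multiples of $w_{j-m}$ and $w_{j+m}$, which centralize $M_j'$. Since $M_j'$ is spanned by
$w_j$ and its iterated brackets with $x_j$ and $x_{j+m}$, the Leibniz rule shows that $\ad x_l$ kills
$M'_j$.

\begin{condition}\label{c3}
If $l\not\equiv j,j+m\pmod f$, then $x_l$ centralizes $M_j'$.
\end{condition}

So each $M_j'$ is an ideal of $\kL$, and $[\kL,\kL]=\sum_jM_j'$ by Condition \ref{c1}. By
Prop.~\ref{finite} some $M_j$ has infinite dimension, and then all of them do, because $\phi$ permutes
them transitively. By Condition \ref{c2} and Prop.~\ref{serre}, there are surjections $M_j\to\kn$ with
$x_j\mapsto\xi$ and $x_{j+m}\mapsto\eta$.

Take now for $d_1,\dots,d_l$ the first $l$ digits of $\delta$. The left hand side of \eqref{word} lies
in $M_j$. Its image in $\kn$ is obtained by applying to $\xi$, in order, an initial segment of the
sequence of operators
\begin{align*}
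&(\ad\eta)^2,\ (\ad\xi)^2,\ (\ad\eta)^2,\ (\ad\xi)^2,\ \dots &&(f\text{ even}),\\
&\ad\eta,\ (\ad\xi)^3,\ (\ad\eta)^2,\ (\ad\xi)^4,\ (\ad\eta)^2,\ (\ad\xi)^4,\ \dots &&(f\text{ odd}).
\end{align*}
By \eqref{strings} the result is never zero. For odd $f$, note that
$(\ad\xi)^3(\ad\eta)\xi=-(\ad\xi)^4\eta$. Hence Prop.~\ref{digits} forces
$\sum_{n\leq l}d_np^{-n}\leq u-1$ for every $l$, and so $u=\sigma_q$.

We can also describe $G$. It is not solvable, since otherwise $\kL$, and with it $\kn$, would be
solvable. Suppose that $\sum_{l\bmod f}c_lx_l=0$. By Condition \ref{c3}, the element
$c_j\xi+c_{j+m}\eta$ centralizes $[\kn,\kn]$, which contains $z^3E_{r1}$, and this forces $c_j=0$. So $G$
needs exactly $f$ generators. Finally $G^{\mathrm{ab}}$ has $1$ as its only break, by the Hasse--Arf
theorem, so it is elementary abelian.

Together with Theorem \ref{theo1} and Propositions \ref{compact} and \ref{transfer}, this proves our
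main result.

\begin{theo}\label{theo2}
Let $K\neq\Q_{p^2}$ be a local field with residue field $\F_q$, where $q=p^f$, $p\geq7$ and $f\geq2$.
Let $\sigma_q$ be given by \eqref{sigma}.
\begin{enumerate}
\item For $v<\sigma_q$, the totally ramified Galois $p$-extensions of $K$ whose upper breaks are at most
$v$ have finite degree and are finite in number.
\item There is an infinite totally ramified Galois $p$-extension $L/K$ with $u(L/K)=\sigma_q$.
\item The group $G$ of any extension as in (2) is not solvable, and $G^{\mathrm{ab}}\cong(\Z/p\Z)^f$. Its
Lie algebra $\kL$ has generators $x_j$, $j\in\Z/f\Z$, satisfying Conditions \ref{c1}--\ref{c3}, and each
pair $x_j,x_{j+m}$ generates a central extension of $\kn$.
\end{enumerate}
\end{theo}

\section{Polynomials of degree $p^n$ generating a Galois extension}

Let $K$ be as in Theorem \ref{theo2}, and let $s_n$ be the least value of $s(L/K)$ over the admissible
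extensions of degree $p^n$. An infinite admissible extension has Galois subextensions of every degree
$p^n$, so $s_n\leq\sigma_q$.

Conversely, fix $0<v<\sigma_q$. For an admissible $L/K$ of degree $p^n$, the fixed field of $G^v$ has last
break at most $v$. By Theorem \ref{theo2} its degree is bounded by a constant $B=B(K,v)$. So
$|G^v|\geq p^n/B$, and for $p^n>B$ we have $u(L/K)\geq v$ and, by \eqref{mean},
\begin{equation}\label{lower}
s(L/K)\geq v\bigl(1-Bp^{-n}\bigr)+\bigl(u(L/K)-v\bigr)\bigl(1-p^{-1}\bigr).
\end{equation}
Letting $v$ tend to $\sigma_q$ we find that $s_n\to\sigma_q$.

We give the monic Eisenstein polynomials of degree $p^n$ the Haar measure of total mass $1$. By Serre's
theorem \cite{Se2}, those which generate a field isomorphic to a given $L$ have measure
$q^{-(v_L(\kD)-p^n+1)}/|\Aut(L/K)|$. The proportion which generate a Galois extension is therefore
\[
P_n=p^{-n}\sum_Lq^{-s(L/K)p^n},
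\]
where $L$ runs over the admissible extensions of degree $p^n$. In particular
$P_n\geq p^{-n}q^{-s_np^n}$. On the other hand, by Prop.~\ref{compact} and the inequality $u\leq2s$, the
extensions with $s(L/K)\geq\lambda$ contribute at most
\begin{equation}\label{tail}
\sum_{j\geq0}p^{n^3+n(2f(\lambda+j+1)+1)}\,q^{-(\lambda+j)p^n}=q^{-\lambda p^n+O(n^3)},
\end{equation}
uniformly for bounded $\lambda\geq0$. Taking $\lambda=s_n$ gives $P_n=q^{-s_np^n+O(n^3)}$. Taking
$\lambda=\sigma_q+1/n$ shows that all but a vanishing part of $P_n$ comes from extensions with
$s(L/K)\leq\sigma_q+1/n$.

Consider any sequence of such extensions $L_i$, with degrees tending to infinity. By \eqref{lower} we
have $u(L_i/K)\to\sigma_q$. So for large $i$ the abelianization of $\Gal(L_i/K)$ has $1$ as its only
break, and it is elementary abelian of rank at most $f$. Suppose that along a subsequence this rank is
less than $f$, or that the derived length is bounded. Then Prop.~\ref{compact} gives an infinite
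admissible extension with the same property and with last break at most $\sigma_q$. This contradicts
Theorem \ref{theo2}, and we have proved the following.

\begin{theo}\label{theo3}
Let $K$ be as in Theorem \ref{theo2}, and let $n\to\infty$.
\begin{enumerate}
\item The least exponent of the different of a totally ramified Galois extension of $K$ of degree $p^n$
is $(1+\sigma_q+o(1))p^n$.
\item The proportion of Eisenstein polynomials of degree $p^n$ over $K$ which generate a Galois
extension is $q^{-(\sigma_q+o(1))p^n}$.
\item Fix $\epsilon>0$ and $h\geq1$. Among the polynomials in (2), a proportion tending to $1$ have last
upper break within $\epsilon$ of $\sigma_q$, and a Galois group with abelianization $(\Z/p\Z)^f$ and
derived length greater than $h$.
\end{enumerate}
\end{theo}

\section{Serre relations in characteristic $p$}

It remains to prove Prop.~\ref{serre}. We work over $k=\overline\F_p$, and we first write down $\kn$.

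If $r=2$, let $V_j=\mathfrak{sl}_2$ for all $j$, with basis $E_{21}$, $E_{11}-E_{22}$, $E_{12}$. If
$r=3$, let $V_j$ have the basis
\begin{align*}
&E_{31},\quad E_{21}-E_{32},\quad E_{11}-2E_{22}+E_{33},\quad E_{12}-E_{23},\quad E_{13}
&&(j\text{ odd}),\\
&E_{21}+E_{32},\quad E_{11}-E_{33},\quad E_{12}+E_{23} &&(j\text{ even}).
\end{align*}
These are the eigenspaces of the involution $Y\mapsto-JY^{\mathrm t}J$ of $\mathfrak{sl}_3$, where
$J=E_{13}-E_{22}+E_{31}$. In each list $\ad\xi$ sends every vector to a non-zero multiple of the next
one, and kills the last. Moreover $[E_{r1},V_j]$ contains the first vector of $V_{j+1}$. Hence
\begin{equation}\label{loop}
\kn=k\xi\oplus\bigoplus_{j\geq1}z^jV_j .
\end{equation}

Let $\ks$ be the Lie algebra with generators $x,y$ and relations
$(\ad x)^{a+1}y=(\ad y)^{b+1}x=0$. Both $\ks$ and $\kn$ are graded by the degrees $(i,j)$ in the two
generators. Put $\omega(i,j)=i-(r-1)j$. Then $\kn_{i,j}$ consists of the elements of $\kn$ which are
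$z^j$ times a matrix supported on the diagonal of index $\omega(i,j)$.

\begin{lemma}\label{kernel}
The kernel $Z$ of the surjection $\ks\to\kn$ is central, and every non-zero ideal of $\kn$ which is
graded by the total degree has finite codimension.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{reflect}
\dim\ks_{i,j}=\dim\ks_{aj-i,\,j}\quad(j\geq1),\qquad
\dim\ks_{i,j}=\dim\ks_{i,\,bi-j}\quad(i\geq1).
\end{equation}
Put $y_l=(\ad x)^ly$, and let $V$ have basis $y_0,\dots,y_a$. By elimination in free Lie algebras,
$\bigoplus_{j\geq1}\ks_{i,j}$ is the quotient of the free Lie algebra on $V$ by the ideal generated by
the elements $(\ad x)^lS$, $l\geq0$, where $S=(\ad y_0)^by_1$.

As $a<p$, we can identify $V$ with the $a$-th symmetric power of the standard representation of
$\mathrm{SL}_2$, so that $y_l$ has weight $2l-a$ and $\ad x$ is the raising operator. Then
$\mathrm{SL}_2$ acts on the free Lie algebra by automorphisms. The lower unipotent subgroup fixes $y_0$
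and changes $y_1$ by multiples of $y_0$, so it fixes $S$. Since $ab=4$, the weight of $S$ is $-(a+2)$. The
$\mathrm{SL}_2$-module generated by this lowest weight vector is spanned by its images under the divided
powers of the raising operator of order at most $a+2$. Because $a+2<p$, this module is the span of the
$(\ad x)^lS$. The ideal is therefore stable under $\mathrm{SL}_2$. The component $(i,j)$ has weight
$2i-aj$, so the Weyl element gives the first equality in \eqref{reflect}. The second follows by
exchanging $x$ with $y$ and $a$ with $b$.

Both reflections in \eqref{reflect} change the sign of $\omega$. The first lowers $i+j$ when $\omega>0$,
and the second does so when $\omega<0$. So if $\ks_{i,j}\neq0$ and $\omega(i,j)\neq0$, a sequence of
reflections leads from $(i,j)$ to $(1,0)$ or to $(0,1)$. It follows that $\dim\ks_{i,j}=1$. It also
follows that either $\omega=\pm1$, or else $r=3$, $\omega=\pm2$ and $j$ is odd; in this last case $i$ is
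even, so both reflections preserve the parity of $j$. In all these cases $\kn_{i,j}\neq0$ by
\eqref{loop}. Thus $Z$ is contained in the components with $\omega=0$. Since $\ad x$ and $\ad y$ preserve
$Z$ and change $\omega$, they kill $Z$.

Now let $I$ be a non-zero graded ideal of $\kn$. Applying $\ad\xi$ repeatedly, we find in $I$ a non-zero
homogeneous element killed by $\ad\xi$. The kernel of $\ad\xi$ is spanned by $\xi$ and the last vectors
of the spaces $z^jV_j$, and these have distinct total degrees. So $I$ contains one of them. If $r=3$ and
it is $z^j\xi$, then applying $(\ad\xi)^3\ad\eta$ gives a non-zero multiple of $z^{j+1}E_{13}$. In every
case $I$ contains some $z^jE_{1r}$, and hence $z^{j+2}E_{r1}$ by \eqref{strings}. The observations made
before \eqref{loop} now show that $I$ contains $z^lV_l$ for all $l\geq j+2$.
\end{proof}

\begin{proof}[Proof of Prop.~\ref{serre}]
Write $M=\ks/I$, with $I$ a graded ideal. If $I\subseteq Z$, then $M$ maps onto $\kn$ with central
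kernel. Otherwise the image of $I$ in $\kn$ is a non-zero graded ideal, and by Lemma \ref{kernel} all
elements of $\ks$ of large degree lie in $I+Z$. As $Z$ is central and $\ks$ is generated in degree $1$,
all elements of still larger degree lie in $I$. So $M$ has finite dimension.
\end{proof}

\begin{thebibliography}{DDMS}

\bibitem[AS]{AS} A. Abbes and T. Saito, \emph{Ramification of local fields with imperfect residue
fields}, Amer. J. Math. 124 (2002).

\bibitem[Ab1]{Ab1} V. Abrashkin, \emph{Ramification filtration of the Galois group of a local field.
III}, Izv. Math. 62 (1998).

\bibitem[Ab2]{Ab2} V. Abrashkin, \emph{Ramification filtration and differential forms},
arXiv:2105.11968.

\bibitem[BBGS]{BBGS} A. Bassa, P. Beelen, A. Garcia and H. Stichtenoth, \emph{Towers of function fields
over non-prime finite fields}, Mosc. Math. J. 15 (2015), arXiv:1202.5922.

\bibitem[Ca]{Ca} A. Caranti, \emph{Presenting the graded Lie algebra associated to the Nottingham
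group}, J. Algebra 198 (1997).

\bibitem[Da]{Da} C. S. Dalawat, \emph{Serre's ``formule de masse'' in prime degree}, arXiv:1005.2016.

\bibitem[De]{De} P. Deligne, \emph{Les corps locaux de caract\'eristique $p$, limites de corps locaux de
caract\'eristique $0$}, in Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984.

\bibitem[DDMS]{DDMS} J. D. Dixon, M. P. F. du Sautoy, A. Mann and D. Segal, \emph{Analytic pro-$p$
groups}, 2nd ed., Cambridge University Press, 1999.

\bibitem[DV]{DV} V. G. Drinfeld and S. G. Vl\u adu\c t, \emph{The number of points of an algebraic
curve}, Funct. Anal. Appl. 17 (1983).

\bibitem[EK]{EK} G. G. Elder and K. Keating, \emph{A converse to the Hasse--Arf theorem},
arXiv:2302.00222.

\bibitem[In]{In} E. Inaba, \emph{On matrix equations for Galois extensions of fields with characteristic
$p$}, Natur. Sci. Rep. Ochanomizu Univ. 12 (1961).

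\bibitem[Ka]{Ka} V. G. Kac, \emph{Infinite dimensional Lie algebras}, 3rd ed., Cambridge University
Press, 1990.

\bibitem[Lb]{Lb} A. Lbekkouri, \emph{On the construction of normal wildly ramified extensions over
$\Q_p$ ($p\neq2$)}, Arch. Math. 93 (2009).

\bibitem[Ma]{Ma} E. Maus, \emph{On the jumps in the series of ramifications groups}, Bull. Soc. Math.
France, M\'em. 25 (1971).

\bibitem[Mi]{Mi} H. Miki, \emph{On the ramification numbers of cyclic $p$-extensions over local fields},
J. Reine Angew. Math. 328 (1981).

\bibitem[Mo]{Mo} M. Monge, \emph{A characterization of Eisenstein polynomials generating cyclic
extensions of degree $p^2$ and $p^3$ over an unramified $\mathfrak p$-adic field}, arXiv preprint, 2011.

\bibitem[Se1]{Se1} J.-P. Serre, \emph{Local fields}, Springer, 1979.

\bibitem[Se2]{Se2} J.-P. Serre, \emph{Une ``formule de masse'' pour les extensions totalement
ramifi\'ees de degr\'e donn\'e d'un corps local}, C. R. Acad. Sci. Paris 286 (1978).

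\bibitem[Wi]{Wi} J.-P. Wintenberger, \emph{Le corps des normes de certaines extensions infinies de corps
locaux; applications}, Ann. Sci. \'Ecole Norm. Sup. 16 (1983).

\bibitem[Zi]{Zi} T. Zink, \emph{Degeneration of Shimura surfaces and a problem in coding theory}, in
Fundamentals of Computation Theory, Lecture Notes in Comput. Sci. 199, Springer, 1985.

\end{thebibliography}

\end{document}
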